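# A counterexample to Branson's conjecture on extremal determinants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Branson conjectured in 1993 that on every even-dimensional sphere the round metric extremizes the determinants of the conformal Laplacian and of the squared Dirac operator, among conformal metrics of fixed volume. This is known in dimensions 2, 4 and 6. We disprove the Dirac assertion in every sufficiently large even dimension. In these dimensions the Dirac determinant has neither a maximum nor a minimum in any conformal class on any closed spin manifold. For the conformal Laplacian, we show that the inequality on which the known cases rest also fails in high dimensions.

## 1. Introduction

Let $(M,g)$ be a closed Riemannian manifold of even dimension $n=2j$. Let $L_g$ be its conformal Laplacian and, if $M$ is spin, $D_g$ its Dirac operator. Determinants are defined by $\log\det B=-\zeta_B'(0)$, with zero eigenvalues omitted.

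**Conjecture** (Branson [5]; see [15, §1]). Among metrics on $S^n$ that are conformal to the round metric $g_0$ and have the same volume, $(-1)^{n/2}\det L$ and $-(-1)^{n/2}\det D^2$ are minimized exactly at the pullbacks of $g_0$ by conformal diffeomorphisms.

### Previous results

The conjecture was proved for $n=2$ by Onofri [16] (see also Osgood–Phillips–Sarnak [17]), for $n=4$ by Branson–Chang–Yang [7], and for $n=6$ by Branson [5, 6].

Extremal metrics exist in every conformal class on a surface [17], and in many conformal classes on four-manifolds (Chang–Yang [10]). Chang–Qing [9] treated four-manifolds with boundary. Ache–Chang [1] used their sharp fourth-order trace inequality to find the extremals of the main term of the determinant on the four-ball.

For $n\ge 8$, Díaz [11] computed the coefficient of the main ($Q$-curvature) term for $L$. Møller [15] proved that the second variation has the conjectured sign outside a finite-dimensional space of directions. Ørsted's recent lectures [18] record that the low-dimensional pattern is expected to continue for both operators.

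### New results

**Theorem 1.** There is $n_0$ with the following property. Let $(M,g)$ be a closed spin manifold of even dimension $n\ge n_0$. Then there are a constant $C$ and smooth metrics $g_\lambda^\pm$ conformal to $g$, with the same volume as $g$, such that $C^{-1}g\le g^\pm_\lambda\le Cg$ and
$$\log\det D^2_{g_\lambda^\pm}\longrightarrow\pm\infty\qquad(\lambda\to\infty).$$
In particular, Branson's conjecture is false on $S^n$ for every even $n\ge n_0$.

The second result concerns $L$. Let $P_n$ be the critical GJMS operator of the round sphere and $d\sigma$ its normalized volume. The constant term in the heat trace of $L_{g_0}$ is [11, 12]
$$z_n=\frac{2}{n!}\int_0^1\prod_{i=0}^{j-1}(t^2-i^2)\,dt .$$
The main term of $(-1)^j\log\det L_{e^{2w}g_0}$ is
$$\mathcal M(w)=|z_n|\int_{S^n}\Big(\frac{wP_nw}{(n-1)!}+2w\Big)d\sigma .$$
Beckner's inequality [4] says that $\mathcal M(w)\ge0$ when $\int e^{nw}d\sigma=1$. For $n=2,4,6$, the conjecture for $L$ follows because
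$$(-1)^j\log\frac{\det L_{e^{2w}g_0}}{\det L_{g_0}}-\kappa\,\mathcal M(w)\tag{1}$$
is nonnegative under this constraint when $\kappa=1$.

**Theorem 2.** For every $\kappa>0$ and all sufficiently large even $n$, the functional (1) is unbounded below on $\{w\in C^\infty(S^n):\int e^{nw}d\sigma=1\}$.

We do not compute $n_0$. The assertion of the conjecture about $L$ remains open, but Theorem 2 shows that the known method cannot prove it in general.

### Method

We avoid curvature formulas. For periodic conformal factors, we expand the determinant as a sum over closed polygons of frequencies (§3). Four linearly independent frequencies produce a term of order eight with the wrong sign (§4). We then construct a Gaussian random field for which this term exceeds all the others, including the quadratic one, by a factor exponential in $n$ (§§5–6).

The expansion in §3 adapts two known ideas: the Fourier representation of heat invariants [3], and the computation of anomaly functionals by large-mass expansion [13].

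## 2. Reduction to periodic functions

Let $B_g$ be $D_g^2$, or $L_g$ in the round conformal class of $S^n$. Write the constant term of the small-time expansion of $\operatorname{Tr}(\phi e^{-tB_g})$ as $\int\phi\,U(g)$. In coordinates, write $U(g)=u(g)\,dx$. We use two standard facts [6, 8, 14].

**(a)** The function $u(g)$ is a universal polynomial in the derivatives of the $g_{ab}$, with coefficients smooth in $(g_{ab})$. Every monomial contains exactly $n$ derivatives, and $u(cg)=u(g)$ for constants $c>0$.

**(b)** The numbers $\zeta_{B_g}(0)$ and $\dim\ker B_g$ are conformal invariants. If $g_t=e^{2tw}g$ and $\Pi_t$ is the orthogonal projection onto $\ker B_{g_t}$, then
$$\frac{d}{dt}\log\det B_{g_t}=-2\int w\,U(g_t)+2\operatorname{Tr}(w\Pi_t).$$

Let $w$ be a smooth real function on $\mathbb R^n$, periodic under some lattice, and let $\langle\cdot\rangle$ denote the mean value. For a constant metric $G$, put
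$$A_G(w)=-2\int_0^1\big\langle w\,u(e^{2tw}G)\big\rangle\,dt .$$
Write $A(w)$ when $G$ is the Euclidean metric $g_E$. By (a), $A$ is a polynomial functional of degree at most $n+1$.

**Lemma 3.** Suppose $A(w)\ne0$. Then there are uniformly bounded $w_\lambda\in C^\infty(M)$ such that $e^{2w_\lambda}g$ has the volume of $g$, and $\lambda^{-n}\log\det B_{e^{2w_\lambda}g}$ converges to a nonzero number with the sign of $A(w)$.

*Proof.* Choose coordinates with $g(0)=g_E$. Let $0\le\chi\le1$ be a cutoff supported in $\{|x|\le\epsilon\}$ and equal to $1$ on $\{|x|\le\epsilon-\epsilon^2\}$. Put $w_\lambda(x)=\chi(x)w(\lambda x)$.

By (a), $u(e^{2tw_\lambda}g)$ is a polynomial in the derivatives of $w_\lambda$. Every term in which a derivative falls on $\chi$ or $g$ is $O(\lambda^{n-1})$. The kernel term in (b) is $O(1)$. Averaging over the fast variable gives
$$\lim_{\lambda\to\infty}\lambda^{-n}\log\det B_{e^{2w_\lambda}g}=\int A_{g(x)}\big(\chi(x)w\big)\,dx ,$$
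where $\chi(x)$ is treated as a constant inside $A_{g(x)}$. As $\epsilon\to0$, the right side equals $\operatorname{vol}\{|x|\le\epsilon\}\,(A(w)+o(1))$. Fix a small $\epsilon$.

Finally, add a bounded constant $c_\lambda$ to $w_\lambda$ to restore the volume. This changes $\log\det$ by $-2c_\lambda\zeta_{B_g}(0)=O(1)$. ∎

## 3. The polygon expansion

Let $N$ be the rank of the bundle, so $N=2^j$ for spinors and $N=1$ for $L$. Put $\tau=N^{-1}\operatorname{tr}$, and normalize
$$F(w)=(-1)^{j-1}\,\frac{(4\pi)^j\,j!}{N}\,A(w).$$
The flat Dirac operator is $D=-\mathrm i\sum\gamma_a\partial_a$, with Hermitian matrices satisfying $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}$. Write $\gamma(k)=\sum k_a\gamma_a$.

With $m=e^w$ and a formal parameter $h$, define
$$V=m^2-1-h\,\gamma(\nabla m)\quad\text{for }D^2,\qquad V=m^2-1\quad\text{for }L .$$
If $w$ is a trigonometric polynomial, each term of $V$ as a power series in $w$ is a finite sum of *letters*. A letter has the form $ve^{\mathrm iq\cdot x}$ or $h\,ve^{\mathrm iq\cdot x}$, with $v$ a constant matrix.

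A *word* is a sequence of $r\ge1$ letters such that $q_1+\dots+q_r=0$ and the number of letters carrying $h$ is an even number $2b\le n$. Its polygon has vertices $y_i=q_1+\dots+q_i$. On the simplex $\Delta_r=\{s_i\ge0,\ \sum s_i=1\}$, with measure $ds=ds_1\cdots ds_{r-1}$, put
$$\operatorname{Var}(s)=\sum s_i|y_i|^2-\Big|\sum s_iy_i\Big|^2 .$$

**Proposition 4.** As a formal power series in $w$, $F(w)$ is the sum over all words of
$$\frac{(-1)^{r-b-1}(r-b-1)!}{r}\;\frac{j!}{(j-b)!}\;\tau(v_1\cdots v_r)\int_{\Delta_r}\operatorname{Var}(s)^{j-b}\,ds .\tag{2}$$

*Proof. Step 1: a trace.* Consider formal symbols $a=\sum_k h^ka_k(x,\xi)$ that are periodic in $x$. Say that $a$ has order $d$ if each $a_k$ is a symbol of order $d-k$ in $\xi$. The product is
$$a\#b=\sum_\mu\frac{h^{|\mu|}}{\mu!}\,\partial_\xi^\mu a\;(-\mathrm i\partial_x)^\mu b .$$
All products and inverses below are taken in this algebra. For $a$ of negative order, set
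$$\operatorname{TR}(a)=(2\pi)^{-n}\int_{\mathbb R^n}\langle\operatorname{tr}a_n\rangle\,d\xi .$$
If the orders of $a$ and $b$ have negative sum, then $\operatorname{TR}(a\#b)=\operatorname{TR}(b\#a)$. This follows by integration by parts, since the boundary terms in $\xi$ have order less than $1-n$.

Seeley's formula for the heat coefficient [14] gives
$$\langle\phi\,u(g)\rangle=\operatorname{TR}\big(\phi\,(h^2B_g+1)^{-1}\big).\tag{3}$$
Indeed, the coefficient of $h^n$ in $(h^2B_g+1)^{-1}$ is the term of degree $-2-n$ in the symbol of $(B_g-z)^{-1}$, evaluated at $z=-1$. The $\xi$-integral of that term is homogeneous of degree $-1$ in $z$. Its contour integral against $e^{-z}$ therefore returns its value at $z=-1$.

*Step 2: a logarithm.* Put $m=e^{tw}$. The Dirac operator of $m^2g_E$ is conjugate to $m^{-1}D$ by a multiplication operator. With $Z_\pm=hD\pm\mathrm im$, we have
$$\big(h^2(m^{-1}D)^2+1\big)^{-1}=\tfrac1{2\mathrm i}\,(Z_-^{-1}-Z_+^{-1})\,m,\qquad \dot Z_\pm=\pm\mathrm i\,wm .$$
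Put $H_0=1-h^2\Delta$ and $H=Z_+Z_-=H_0+V$. By (3) and cyclicity,
$$-\frac{d}{dt}A(tw)=2\langle w\,u(m^2g_E)\rangle=\operatorname{TR}(\dot Z_+Z_+^{-1}+\dot Z_-Z_-^{-1})=\operatorname{TR}(\dot HH^{-1}).$$
The conformal Laplacian of $m^2g_E$ is conjugate to $-m^{-2}\Delta$. So (3) gives $-\frac{d}{dt}A(tw)=\operatorname{TR}(\dot HH^{-1})$ in that case too, with $H=m^2-h^2\Delta=H_0+V$.

In both cases $VH_0^{-1}$ has negative order and vanishes at $t=0$. Hence, as Taylor series in $t$,
$$A(tw)=\sum_{r\ge1}\frac{(-1)^r}{r}\operatorname{TR}\big((VH_0^{-1})^r\big).$$

*Step 3: evaluation.* Insert $r$ letters, $l$ of which carry $h$. The mean in $x$ vanishes unless $\sum q_i=0$. In that case the symbol is $h^lv_1\cdots v_r$ times
$$\prod_i\frac1{1+|\xi-hy_i|^2}=(r-1)!\int_{\Delta_r}\frac{ds}{\big(1+|\xi-h\sum s_iy_i|^2+h^2\operatorname{Var}(s)\big)^{r}} .$$
We need the coefficient of $h^{n-l}$. Expanding the shift in $\xi$ produces derivatives of symbols of order less than $1-n$, and these integrate to zero. So only $l=2b\le n$ contributes.

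Using $\int(1+|\xi|^2)^{-a}d\xi=\pi^j(a-j-1)!/(a-1)!$ with $a=r+j-b$, the $\xi$-integral of the coefficient is
$$(-1)^{j-b}\,\pi^j\,\frac{(r-b-1)!}{(j-b)!}\int_{\Delta_r}\operatorname{Var}^{j-b}ds .$$
This gives (2). ∎

Until §7, $F$ refers to the Dirac operator. Words of length one contribute zero, and words of length two give
$$F(2\epsilon\cos x_1)=\epsilon^2\,\frac{j(2j-1)}{2j+1}\int_0^1\big(s(1-s)\big)^{j-1}ds+O(\epsilon^3).\tag{4}$$
For $n=2$ this agrees with Polyakov's formula $A(w)=\frac1{12\pi}\langle|\nabla w|^2\rangle$.

By (4), $F$ takes positive values. By Lemma 3, **Theorem 1 follows once we show that $F$ takes a negative value for all large even $n$.**

## 4. A term with the wrong sign

We take conformal factors of the form $w=\psi(f)$, where
$$\psi(t)=\sum_{d=1}^8\frac{(-1)^{d-1}t^d}{d}.$$
Then $m=e^{\psi(f)}=1+f+O(f^9)$, and $F(\psi(f))$ is a polynomial in $f$ of degree at most $8(n+1)$. The functions $e^{\psi}$ and $e^{2\psi}$ are entire, so their Taylor coefficients are bounded. From now on, $C$ and $c$ denote positive constants independent of $n$ and $p$.

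Let $\Phi_p(k_1,\dots,k_p)$ be the coefficient of $\prod_a z_az_a'$ in $F(\psi(f))$ when
$$f=\sum_{a=1}^p\big(z_ae^{\mathrm ik_a\cdot x}+z_a'e^{-\mathrm ik_a\cdot x}\big).$$
This is defined for rational $k_a$ and extends to a polynomial that is even in each $k_a$.

The words contributing to $\Phi_p$ come from ordered partitions of the $2p$ labels $\pm k_a$ into $r$ nonempty blocks. A block with $d$ labels and sum $q$ supplies one of two letters:

- $v=d!\,[t^d]e^{2\psi(t)}$, without $h$;
- $v=-\mathrm i\,d!\,\big([t^d]e^{\psi(t)}\big)\,\gamma(q)$, with $h$.

For $S\subset\{1,\dots,p\}$ put
$$k_S=\sum_{a\in S}k_a,\qquad\beta_S=k_S\cdot k_{S^c},\qquad K=\sum_ak_a,\qquad R=\frac{|K|}2,\qquad R_*=\frac12\max_\pm\Big|\sum_a\pm k_a\Big| .$$

Along a polygon, the coefficient of $k_a$ stays in $\{0,1\}$ or stays in $\{-1,0\}$. Since $\operatorname{Var}$ is translation invariant, we may translate the polygon so that
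$$y_i=\tfrac12\big(k_{S_i}-k_{S_i^c}\big).$$
Passing the label $k_a$ adds $a$ to $S_i$, and passing $-k_a$ removes it. As $|y_i|^2=R^2-\beta_{S_i}$, we get
$$\operatorname{Var}(s)=R^2-\sum s_i\beta_{S_i}-\Big|\sum s_iy_i\Big|^2 .\tag{5}$$

**Lemma 5.** $|\Phi_p|\le(Cp^2j)^p\,R_*^n$.

*Proof.* We have $|y_i|\le R_*$, so $\operatorname{Var}\le R_*^2$ and $|q_i|\le2R_*$. Also $b\le p$, and $\Delta_r$ has measure $1/(r-1)!$. Hence a word with block sizes $d_i$ contributes at most $(Cj)^pR_*^n\prod d_i!$.

The sum of $\prod d_i!$ over all ordered partitions is $(2p)!\,2^{2p-1}$. Each partition gives at most $2^{2p}$ words. ∎

Now let $p=4$. Put $v(\{a\})=-\mathrm i\gamma(k_a)$ and $v(\{a,a'\})=2$, and define
$$T=\sum_{(I_1,\dots,I_l)}\frac{v(I_1)\cdots v(I_l)}{\prod_{i=1}^{l-1}\beta_{I_1\cup\dots\cup I_i}} .\tag{6}$$
The sum runs over ordered partitions of $\{1,2,3,4\}$ into blocks of size one or two.

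Normalized traces of products of the $\gamma(k_a)$ are polynomials in the Gram matrix $\Gamma=(k_a\cdot k_b)$, and these polynomials do not depend on $n$.

**Lemma 6.** Let $\Gamma$ range over a compact set of positive definite matrices with positive entries. Then, uniformly as $j\to\infty$,
$$\Phi_4=-3\sqrt\pi\;j^{-5/2}R^{n+4}\big(\tau(T^2)+o(1)\big).$$

*Proof.* Here $\beta_S\ge c$ unless $S$ is empty or full. Suppose the empty set or the full set is missing from the $S_i$. Then (5) and compactness give $\operatorname{Var}\le(1-c)R^2$, so the word is negligible.

If both sets occur, the word is a cyclic rotation of an ordered partition of the four labels $k_a$, followed by an ordered partition of the four labels $-k_a$. The $r$ rotations contribute equally, which cancels the factor $1/r$ in (2).

In such a word each of the vertices $\pm K/2$ occurs once. Call their weights $s_\pm$, and let a prime denote a sum or product over the other $r-2$ vertices. By (5),
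$$\operatorname{Var}/R^2\le1-c\Big(\sum{}'s_i+(s_+-s_-)^2\Big).$$
Substitute $s_i=x_i/j$ at the other vertices and $s_+-s_-=x_0/\sqrt j$. Dominated convergence gives
$$\int_{\Delta_r}\operatorname{Var}^{j-b}ds=(1+o(1))\,R^{n-2b}\,\frac{\sqrt\pi}{2\sqrt j}\,\prod{}'\frac{R^2}{j\,\beta_{S_i}} .\tag{7}$$
So the word contributes $O(j^{3/2-(r-b)}R^n)$.

Since $m=1+f+O(f^9)$, only three kinds of letter occur:

- singletons with $v=-\mathrm i\gamma(\pm k_a)$, of which there are $2b$;
- singletons with $v=2$, say $l_1$ of them;
- pairs with $v=2$, say $l_2$ of them.

From $2b+l_1+2l_2=8$ and $r=2b+l_1+l_2$ we get $r-b=4+l_1/2$. The leading words are therefore those with $l_1=0$, and for them $(-1)^{r-b-1}(r-b-1)!=-6$.

Summing these words by means of (2) and (7) gives
$$-3\sqrt\pi\,j^{-5/2}R^{n+4}\big(\tau(T(k)\,T(-k))+o(1)\big).$$
Every term of (6) has an even number of singletons, so $T(-k)=T(k)$. ∎

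The two-frequency analogue of $T$ vanishes identically:
$$2-\frac{\gamma(k_1)\gamma(k_2)+\gamma(k_2)\gamma(k_1)}{k_1\cdot k_2}=0 .$$
This resembles the absence of backscattering for Dirac fermions [2]. The next lemma shows that the cancellation can fail for four frequencies.

**Lemma 7.** Let $k_1,\dots,k_4$ be linearly independent. Suppose that
$$k_1\cdot k_2=t_1t_2+\eta,\qquad k_a\cdot k_b=t_at_b\quad\text{for the other pairs }a<b,$$
where $t_a>0$, $\eta>0$, $t_1\ne t_2$ and $t_3\ne t_4$. Then $\tau(T^2)>0$.

*Proof.* Reversing an ordered partition preserves its denominator in (6), because $\beta_S=\beta_{S^c}$. Each term contains an even number of factors $-\mathrm i$. Hence $T$ is Hermitian, and it suffices to show that $T\neq0$.

The degree-four component of $T$ in the Clifford algebra comes only from partitions into singletons. It equals $k_1\wedge k_2\wedge k_3\wedge k_4$ times
$$\sum_{\pi\in S_4}\frac{\operatorname{sgn}\pi}{\beta_{\pi(1)}\,\beta_{\pi(1)\pi(2)}\,\beta_{\pi(4)}}=-\frac{2\Sigma}{\beta_1\beta_2\beta_3\beta_4},$$
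where
$$\Sigma=\frac{(\beta_1-\beta_2)(\beta_3-\beta_4)}{\beta_{12}}-\frac{(\beta_1-\beta_3)(\beta_2-\beta_4)}{\beta_{13}}+\frac{(\beta_1-\beta_4)(\beta_2-\beta_3)}{\beta_{14}} .$$

The first fraction equals $(t_1-t_2)(t_3-t_4)$. For the second, we have
$$\beta_1-\beta_3=(t_1-t_3)(t_2+t_4)+\eta,\qquad\beta_2-\beta_4=(t_2-t_4)(t_1+t_3)+\eta,$$
and $\beta_{13}=(t_1+t_3)(t_2+t_4)+\eta$. It follows that
$$\frac{(\beta_1-\beta_3)(\beta_2-\beta_4)}{\beta_{13}}=(t_1-t_3)(t_2-t_4)+\eta-\frac{4\eta\,t_3t_4}{\beta_{13}} .$$
The third fraction is obtained by exchanging $3$ and $4$.

The polynomial parts cancel in $\Sigma$, and $\beta_{14}-\beta_{13}=(t_1-t_2)(t_3-t_4)$. Therefore
$$\Sigma=\frac{4\eta\,t_3t_4\,(t_1-t_2)(t_3-t_4)}{\beta_{13}\,\beta_{14}}\ne0 .$$
The Clifford algebra acts faithfully on spinors in even dimensions, so $T\ne0$. ∎

## 5. A random field that selects this term

Let $\nu$ be an even positive measure on $\mathbb R^n$ with compact support. Define
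$$\mathcal E(\nu)=\sum_{p=1}^{4(n+1)}\frac1{2^p\,p!}\int\Phi_p\,d\nu^{\otimes p}.$$

**Lemma 8.** If $\mathcal E(\nu)<0$, then $F(w)<0$ for some smooth real periodic $w$.

*Proof.* The $\Phi_p$ are polynomials. By weak approximation within a fixed ball, we may assume that $\nu$ is supported on finitely many rational points. Put
$$f=\sum_k\sqrt{\nu(\{k\})}\,\big(\xi_k\cos k\cdot x+\xi'_k\sin k\cdot x\big),$$
with independent standard Gaussians $\xi_k,\xi_k'$. This field is periodic and has covariance $\int e^{\mathrm ik\cdot(x-x')}d\nu(k)$.

Since $F(\psi(f))$ is a polynomial in $f$, Wick's formula gives $\mathbb E\,F(\psi(f))=\mathcal E(\nu)$. So $F(\psi(f))<0$ for some realization of $f$. ∎

### The measure

Fix $d_1,\dots,d_4>0$ that are linearly independent over $\mathbb Q$ and have sum $1$. Then the only $\alpha\in\mathbb Z_{\ge0}^4$ with $\alpha\cdot d=1$ is $\mathbf 1=(1,1,1,1)$. Put
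$$\rho_a=\sqrt{d_a(1+d_a)},\qquad\theta_a=(1+d_a)e^{-2d_a}<1 .$$

Let $0\le\delta\le1$. Let $\omega$ be uniform on the unit sphere of $\mathbb R^{n-1}$, and let $\sigma$ be an independent uniform sign. Let $\nu_a$ be the law of $(\rho_a\omega,\delta\sigma)$ for $a=1,2$, and the law of $(\rho_a\omega,0)$ for $a=3,4$. Set
$$\nu=\sum_{a=1}^4\theta_a^{\,j}\,\nu_a .$$

Let $\mathbb E_\alpha$ denote expectation over $p=|\alpha|$ independent vectors, $\alpha_a$ of which have law $\nu_a$. Then
$$\mathcal E(\nu)=\sum_{1\le|\alpha|\le4(n+1)}\frac{\theta^{j\alpha}}{2^{|\alpha|}\,\alpha!}\;\mathbb E_\alpha\Phi_{|\alpha|}.\tag{8}$$

Fix $\alpha$. Write $\rho_i,d_i,\theta_i$ for the parameters of the $i$-th vector, and $\rho=(\rho_1,\dots,\rho_p)^{\mathsf T}$. Let $G$ be the Gram matrix of the $p$ unit vectors $\omega_i$. For large $n$, it has density proportional to $(\det G)^{(n-p-2)/2}$ on the compact set of positive semidefinite matrices with unit diagonal. The maximum of $\det G$ on this set is $1$. Laplace's principle therefore gives
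$$\lim_{j\to\infty}\big(\theta^{j\alpha}\,\mathbb E_\alpha|K|^n\big)^{1/j}=\Lambda_\alpha(\delta):=\theta^\alpha\max_G\big(\rho^{\mathsf T}G\rho+(\alpha_1+\alpha_2)^2\delta^2\big)\det G .\tag{9}$$

**Lemma 9.** We have $\Lambda_\alpha(0)\le4e^{-2}$, with equality exactly for $\alpha=\mathbf 1$. In that case the maximum is attained at
$$\rho_a\rho_b\,G_{ab}=d_ad_b+d_a\delta_{ab}.\tag{10}$$

*Proof.* Let $\omega_i$ be unit vectors with a nonsingular Gram matrix $G$, and let $K=\sum\rho_i\omega_i$. Choose a unit vector $\mathbf n$ orthogonal to all the $\omega_i$. Put
$$\mathbf e=\frac{K/|K|+\mathbf n}{\sqrt2},\qquad x_i=\omega_i\cdot\mathbf e,\qquad X=\sum\rho_ix_i=\frac{|K|}{\sqrt2}.$$

The Gram determinant of $(\mathbf e,\omega_1,\dots,\omega_p)$ equals $\frac12\det G$. By Hadamard's inequality in $\mathbf e^\perp$, it is at most $\prod(1-x_i^2)$.

The function $\log(1-x^2)$ is strictly concave. Its tangent line at $x=d_i/\rho_i$ gives
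$$\theta_i(1-x_i^2)\le e^{-2\rho_ix_i},$$
with equality only if $\rho_ix_i=d_i$. Therefore
$$\theta^\alpha|K|^2\det G\le4X^2e^{-2X}\le4e^{-2}.$$
Equality forces $1=X=\alpha\cdot d$, hence $\alpha=\mathbf 1$.

Conversely, the matrix (10) has $|K|^2=2$ and $\det G=2/\prod(1+d_a)$, so it gives equality. ∎

For $\alpha=\mathbf 1$, the logarithm of the function maximized in (9) is strictly concave. It therefore has a unique maximizer $G^\delta$. This matrix is positive definite and converges to (10) as $\delta\to0$.

Let $\Gamma^\delta$ be the Gram matrix of $k_1,\dots,k_4$ when $G=G^\delta$ and $\sigma_1=\sigma_2$.

**Lemma 10.** For small $\delta>0$, vectors with Gram matrix $\Gamma^\delta$ satisfy the hypotheses of Lemma 7 with $\eta=\delta^2$.

*Proof.* Write $G=G^\delta$ and $Z=\rho^{\mathsf T}G\rho+4\delta^2$. Stationarity in the off-diagonal entries says that the positive definite matrix $Y=G^{-1}+\rho\rho^{\mathsf T}/Z$ is diagonal. Inverting,
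$$G=Y^{-1}+\frac{(Y^{-1}\rho)(Y^{-1}\rho)^{\mathsf T}}{Z-\rho^{\mathsf T}Y^{-1}\rho}.$$
The denominator is positive because $G^{-1}$ is positive definite. Hence $\rho_a\rho_bG_{ab}=t_at_b$ for $a\ne b$, with all $t_a>0$.

By (10), $t_at_b\to d_ad_b$ as $\delta\to0$, and so $t_a\to d_a$. Thus the $t_a$ are distinct for small $\delta$. The last coordinate adds $\delta^2$ to $k_1\cdot k_2$, leaves the other off-diagonal entries unchanged, and preserves positive definiteness. ∎

## 6. Proof of Theorem 1

We make three choices, in order, none of which depends on $n$.

1. Let $\theta_*=\max\theta_a$. Choose $p_0\ge4$ such that $4p^2\theta_*^{p/2}\le e^{-2}$ for all $p>p_0$.
2. Choose $\delta>0$ so that Lemma 10 applies, and so that $\Lambda:=\Lambda_{\mathbf 1}(\delta)$ exceeds $\Lambda_\alpha(\delta)$ for every $\alpha\ne\mathbf 1$ with $|\alpha|\le p_0$. This is possible by Lemma 9 and continuity. Note that $\Lambda>4e^{-2}$.
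3. Choose a compact neighborhood $\mathcal U$ of $\Gamma^\delta$, consisting of positive definite matrices with positive entries, on which $\tau(T^2)>0$. This is possible by Lemmas 7 and 10.

We now estimate the terms of (8) as $n\to\infty$.

**Terms with $|\alpha|>p_0$.** The measure $\nu$ has mass at most $4\theta_*^j$ and is supported in $\{|k|\le2\}$, so $R_*\le p$. Recall that $p\le4(n+1)$. By Lemma 5, the terms with $|\alpha|=p$ have total absolute value at most
$$(Cn^3)^p\,p^n\,\theta_*^{jp}\le2^{-n}e^{-2j}\big(Cn^3\theta_*^{j/2}\big)^p .$$
For large $n$, their sum over $p>p_0$ is at most $2^{-n}e^{-2j}$.

**Terms with $|\alpha|\le p_0$ and $\alpha\ne\mathbf 1$.** Each $\nu_a$ is even, so $\mathbb E_\alpha R_*^n\le2^{p-n}\,\mathbb E_\alpha|K|^n$. By Lemma 5 and (9), these finitely many terms total $O(2^{-n}\Lambda'^j)$ for some $\Lambda'<\Lambda$.

**The term $\alpha=\mathbf 1$.** Let $\Omega$ be the event that the Gram matrix of $(k_1,\dots,k_4)$ lies in $\mathcal U$. Outside $\Omega$, either $\sigma_1\ne\sigma_2$ or $G$ stays away from the unique maximizer $G^\delta$. In both cases the exponential rate in (9) drops strictly. After increasing $\Lambda'<\Lambda$ if necessary, we have
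$$\theta^{j\mathbf 1}\,\mathbb E_{\mathbf 1}\big[|K|^n;\Omega^c\big]=O(\Lambda'^j),\qquad\theta^{j\mathbf 1}\,\mathbb E_{\mathbf 1}\big[|K|^n;\Omega\big]=\Lambda^je^{o(j)}.\tag{11}$$

By Lemma 6, for large $j$,
$$\Phi_4\le-c\,j^{-5/2}\,2^{-n}|K|^n\quad\text{on }\Omega .$$
Since $\Phi_4$ is even in each $k_a$, it is also negative on every image of $\Omega$ under sign changes of the $k_a$.

Let $\Omega'$ be the complement of the union of these images. It is invariant under sign changes and is contained in $\Omega^c$. Lemma 5 then gives
$$\mathbb E_{\mathbf 1}\big[|\Phi_4|;\Omega'\big]\le Cj^4\,\mathbb E_{\mathbf 1}\big[R_*^n;\Omega'\big]\le Cj^4\,2^{-n}\,\mathbb E_{\mathbf 1}\big[|K|^n;\Omega^c\big].$$

**Conclusion.** Combining these estimates with (11),
$$2^n\,\mathcal E(\nu)\le-\Lambda^je^{o(j)}+Cj^4\Lambda'^j+e^{-2j}.$$
The right side is negative for all large $j$.

By Lemma 8, $F$ takes a negative value, and by (4) it takes a positive value. Lemma 3 now gives both families $g_\lambda^\pm$. The threshold $n_0$ does not depend on $(M,g)$, because $F$ does not. ∎

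## 7. Proof of Theorem 2

Now $A$ and $F$ refer to $L$. The operator $P_n$ is self-adjoint, annihilates constants, and has principal part $(-\Delta)^j$. Also $(n-1)!\operatorname{vol}(S^n)=(4\pi)^j(j-1)!$.

The proof of Lemma 3 therefore applies to the functional (1). After multiplying by $(4\pi)^jj!$, it suffices to find a periodic $w$ with
$$-F(w)<\kappa\,j\,|z_n|\,\big\langle w(-\Delta)^jw\big\rangle .\tag{12}$$

Take $w=\frac12\psi(f)$, where $f=2\epsilon\cos x_1$ and $\epsilon^2=e^{-j}$. Then $V=e^{\psi(f)}-1=f+O(f^9)$.

**The left side of (12).** Only even degrees in $f$ contribute. A polygon of degree $2p$ lies in an interval of length $p$. By (2), the part of $F$ of degree $2p$ is bounded in absolute value by
$$C^p\epsilon^{2p}(p/2)^n=C^p\big(p^2e^{-p}/4\big)^j .$$
The function $p^2e^{-p}$ has its unique maximum at $p=2$. So the terms with $p\ne2$ sum to an amount exponentially smaller than $\epsilon^4=e^{-2j}$.

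For $p=2$, the leading words are the four rotations of the word with frequencies $(1,1,-1,-1)$. Formula (7) applies to them with $R=1$ and both $\beta_{S_i}=1$. Thus
$$-F(w)=\big(3\sqrt\pi+o(1)\big)\,j^{-5/2}\epsilon^4 .$$

**The right side of (12).** The coefficient of $e^{2\mathrm ix_1}$ in $w$ is $-\epsilon^2/4+O(\epsilon^4)$. Hence $\langle w(-\Delta)^jw\rangle\ge c\,4^j\epsilon^4$.

Euler's product for the sine gives
$$|z_n|\ge\frac{2\,(j-1)!^2}{n!}\int_0^1\frac{t\sin\pi t}{\pi}\,dt\ge c\,4^{-j}j^{-3/2}.$$
So the right side of (12) is at least $c\,\kappa\,j^{-1/2}\epsilon^4$. This exceeds the left side for all large $j$. ∎

## References

1. A. G. Ache, S.-Y. A. Chang, *Sobolev trace inequalities of order four*, Duke Math. J. 166 (2017), 2719–2748.
2. T. Ando, T. Nakanishi, R. Saito, *Berry's phase and absence of back scattering in carbon nanotubes*, J. Phys. Soc. Japan 67 (1998).
3. R. Bañuelos, A. Sá Barreto, *On the heat trace of Schrödinger operators*, Comm. Partial Differential Equations 20 (1995).
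4. W. Beckner, *Sharp Sobolev inequalities on the sphere and the Moser–Trudinger inequality*, Ann. of Math. 138 (1993), 213–242.
5. T. Branson, *The Functional Determinant*, Lecture Notes Series 4, Seoul National University, 1993.
6. T. Branson, *Sharp inequalities, the functional determinant, and the complementary series*, Trans. Amer. Math. Soc. 347 (1995), 3671–3742.
7. T. Branson, S.-Y. A. Chang, P. Yang, *Estimates and extremals for zeta function determinants on four-manifolds*, Comm. Math. Phys. 149 (1992), 241–262.
8. T. Branson, B. Ørsted, *Conformal geometry and global invariants*, Differential Geom. Appl. 1 (1991).
9. S.-Y. A. Chang, J. Qing, *The zeta functional determinants on manifolds with boundary I, II*, J. Funct. Anal. 147 (1997).
10. S.-Y. A. Chang, P. Yang, *Extremal metrics of zeta function determinants on 4-manifolds*, Ann. of Math. 142 (1995).
11. D. E. Díaz, *Polyakov formulas for GJMS operators from AdS/CFT*, arXiv:0803.0571.
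12. J. S. Dowker, *Determinants and conformal anomalies of GJMS operators on spheres*, arXiv:1010.0566.
13. H. Elvang, T. Olson, *RG flows in d dimensions, the dilaton effective action, and the a-theorem*, JHEP 03 (2013), 034.
14. P. Gilkey, *Invariance Theory, the Heat Equation, and the Atiyah–Singer Index Theorem*, 2nd ed., CRC Press, 1995.
15. N. M. Møller, *Extremal metrics for spectral functions of Dirac operators in even and odd dimensions*, arXiv:0705.3857.
16. E. Onofri, *On the positivity of the effective action in a theory of random surfaces*, Comm. Math. Phys. 86 (1982).
17. B. Osgood, R. Phillips, P. Sarnak, *Extremals of determinants of Laplacians*, J. Funct. Anal. 80 (1988).
18. B. Ørsted, *Conformal symmetries in geometry and harmonic analysis*, arXiv:2603.11036.
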